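\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{Dimension dependence of small zeros of quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to an absolute factor, the optimal constant in the theorem of Cassels and Davenport on small zeros of integral quadratic forms in $n$ variables. It has order $\sqrt n$, whereas the known bounds grow faster than exponentially. We prove the same for Schlickewei's refinement to forms of Witt index $d$ when $n\ge 2d+9$, and we deduce that the optimal scalar gap of Narain lattices grows linearly in the central charge.
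\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $L$ be a Euclidean lattice of rank $n$ and covolume $\Delta$. Let $b:L\times L\to\ZZ$ be a symmetric bilinear form such that
\[
|b(x,y)|\le |x||y|\qquad (x,y\in L_\RR:=L\otimes\RR).
\]
We call $L$, together with its norm and the form $b$, a \textbf{quadratic lattice}. If $b$ is nondegenerate, then $\Delta^2\ge|\det b|\ge1$. A vector $x$ is isotropic if $b(x,x)=0$, and a sublattice is totally isotropic if $b$ vanishes on it. The Witt index of $L$ is the largest rank of a totally isotropic sublattice. Put
\[
\ell(L):=\inf\{|x|: 0\ne x\in L,\ b(x,x)=0\}.
\]

Cassels \cite{Cas55} bounded the least zero of an isotropic integral form in terms of its coefficients. Davenport \cite{Dav57} and Birch and Davenport \cite{BD} recast the bound in the language of lattices, and Schlickewei \cite{Sch} found its dependence on the Witt index. See \cite{Fuk} for a survey. The following explicit version is due to Gaudron and R\'emond. Here $\gamma_k\asymp k$ is Hermite's constant.

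\begin{thm}[{\cite{Sch}, \cite[Corollary 3.2]{GR}; see also \cite[\S 3.4]{Gau}}]\label{thm:old}
Let $L$ be a nondegenerate quadratic lattice of rank $n$, covolume $\Delta$ and Witt index $d\ge1$. Then $L$ has a totally isotropic sublattice of rank $d$ and covolume at most $(2\gamma_{n-d})^{(n-d)/2}\Delta$. In particular,
\[
\ell(L)\le \gamma_d^{1/2}(2\gamma_{n-d})^{\frac{n-d}{2d}}\,\Delta^{1/d}.
\]
\end{thm}

The exponent of $\Delta$ is known to be optimal, by an example of Kneser for $d=1$ \cite[Chapter 6, \S 8]{Cas78} and by \cite{SS} in general. This leaves the constant. The one above is $n^{n/2+o(n)}$ for $d=1$, and its order is at least $n$ for every $d$. We show that the correct order is $\sqrt n$, as in Minkowski's theorem for the shortest vector of an arbitrary lattice.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following properties.
\begin{enumerate}[label=(\roman*)]
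\item Let $L$ be a nondegenerate quadratic lattice of rank $n$, covolume $\Delta$ and Witt index $d\ge1$. Suppose that $d=1$, or $n\ge 2d+9$, or $\Delta\le e^{n^2}$. Then
\[
\ell(L)\le C\sqrt n\,\Delta^{1/d}.
\]
In particular, $\ell(L)\le C\sqrt n\,\Delta$ for every nondegenerate $L$ with a nonzero isotropic vector.
\item For all integers $n\ge 2d\ge2$ and all real $\Delta\ge1$, there is a nondegenerate quadratic lattice of rank $n$, covolume $\Delta$ and Witt index $d$ with $\ell(L)\ge C^{-1}\sqrt n\,\Delta^{1/d}$.
\end{enumerate}
\end{thm}

\begin{rem}
We do not settle the range $2d\le n\le 2d+8$, $\Delta>e^{n^2}$. There our proof gives $\ell(L)\le C\sqrt n\,\Delta^{1/(d-5)}$ for $d>5$, while Theorem \ref{thm:old} gives $\ell(L)\ll n\Delta^{1/d}$. We have not computed a value of $C$.
\end{rem}

Let $A=(a_{ij})$ be a symmetric integer matrix of size $n$, and let $H:=\sum|a_{ij}|$. In its textbook form \cite[Chapter 6, Lemma 8.1]{Cas78}, Cassels' theorem says that if $x^tAx$ has a nonzero integer zero, then it has one with $\max|x_i|\le(3H)^{(n-1)/2}$. Write $\|A\|$ for the operator norm of $A$.

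\begin{cor}\label{cor:matrix}
Suppose $A$ is nonsingular, with singular values $\alpha_1\ge\dots\ge\alpha_n$, and $x^tAx$ has a nonzero integer zero. Then it has one of Euclidean length
\[
|x|\le C\sqrt{n\,\alpha_1\cdots\alpha_{n-1}}\le C\sqrt n\,\min\left(\|A\|,\frac{H}{n-1}\right)^{\frac{n-1}2}.
\]
For every $n\ge2$ there are such matrices, of arbitrarily large norm, all of whose nonzero integer zeros satisfy $|x|\gg\sqrt n\,\|A\|^{(n-1)/2}$, with an absolute implied constant.
\end{cor}

Now let $p,q\ge1$, and equip $\RR^p\oplus\RR^q$ with its Euclidean norm and its standard form of signature $(p,q)$. For a lattice $L$ that is integral and unimodular for this form, $\ell(L)^2$ is Bavard's isotropic Hermite invariant \cite{Bav}. If $p=q=c$ and $L$ is even, then $L$ is a Narain lattice of charge $c$, and $\ell(L)^2/2$ is the scalar gap of the associated conformal field theory. Benjamin and Chang \cite{BC} bounded the scalar gap by the modular bootstrap; their four-derivative bound grows numerically like $c^2/4\pi^2$. Mehra \cite[Theorem 7.2]{Meh} recently proved $\ell(L)\le\gamma_c'$, where $\gamma'_c\asymp c$ is the Berg\'e--Martinet constant. This bound on the gap is sharp for $5\le c\le 8$, and it too is quadratic in $c$. The known lower bound for the optimal gap is linear \cite{ACHT}.

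\begin{cor}\label{cor:narain}
The supremum of $\ell(L)^2$ over unimodular lattices $L\subset\RR^p\oplus\RR^q$ is $\asymp p+q$. The supremum of the scalar gap over Narain lattices of charge $c$ is $\asymp c$. The implied constants are absolute.
\end{cor}

The classical proofs descend from one zero to a shorter one. We instead count zeros with a Gaussian weight, that is, we bound from below the constant term of a theta series. At length $\sqrt n$ the usual asymptotic formula is not available. Already for $\ZZ^n$, the nonzero frequencies in the Poisson summation formula exceed the zero frequency by a factor exponential in $n$. What we know is that this factor is at most $e^{\varepsilon n}$. This follows from the reverse Minkowski theory of Regev and Stephens-Davidowitz \cite{RS} and the solution of the slicing problem by Klartag and Lehec \cite{KL}. By convexity, such a bound is enough for a local limit theorem at most members of a one-parameter family of weights. We then use two Gaussians of different widths to reach the value $0$ exactly.

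On the minor arcs we show that a large Weyl sum produces a smaller counterexample. This step builds on familiar ideas. Playing small zeros against Weyl sums goes back to Birch and Davenport \cite{BD2}. The symplectic lattice attached to a theta series is used systematically in \cite{BGHM}. Our use of it is a version of Davenport's shrinking lemma \cite[Lemma 12.6]{Dav05} that loses only an exponential factor in the rank. Passing to a sublattice on which the form is divisible by an integer is in the spirit of Watson's transformations \cite{Wat}.

Facts on slopes and Gaussian sums are collected in \S\ref{sec:prelim}. In \S\ref{sec:red} we replace a putative counterexample by a minimal one. We estimate its exponential sums in \S\ref{sec:exp} and prove the limit theorem in \S\ref{sec:limit}. Theorem \ref{thm:main} and its corollaries are deduced in \S\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

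We write $e(t):=e^{2\pi it}$. Implied constants are absolute. A lattice $\Gamma$ is a free $\ZZ$-module of finite rank with a Euclidean norm on $\Gamma_\RR$. We denote its Euclidean dual by $\Gamma^\vee$ and its covering radius by $\mu(\Gamma)$. Sublattices may have any rank and need not be saturated. Quotients by saturated sublattices carry the quotient norm. The zero lattice has covolume $1$.

\subsection{Slopes}

A lattice is \textbf{stable} if it has covolume $1$ and all its sublattices have covolume at least $1$. The dual of a stable lattice is stable. By \cite{Stu,Gra}, a lattice $\Gamma$ of rank $m$ has a canonical filtration by saturated sublattices whose successive quotients are dilates $\sigma M$ of stable lattices $M$, with $\sigma$ strictly increasing. List each $\sigma$ with multiplicity the rank of $M$. We call the resulting numbers $\sigma_1\le\dots\le\sigma_m$ the \textbf{slopes} of $\Gamma$.

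Every sublattice of rank $r$ has covolume at least $\sigma_1\cdots\sigma_r$, with equality for the members of the filtration. Hence every quotient of rank $r$ has covolume at most $\sigma_m^r$, and every sublattice of $\Gamma^\vee$ of rank $r$ has covolume at least $\sigma_m^{-r}$. For $\eta>0$, let $\Gamma^{<\eta}$ be the member of the filtration whose slopes are the $\sigma_i<\eta$.

\begin{thm}[{\cite[\S 6]{RS}, \cite{KL}}]\label{thm:cover}
There is an absolute constant $C_0\ge1$ such that $\mu(M)\le C_0\sqrt m$ for every stable lattice $M$ of rank $m$.
\end{thm}

In \cite{RS} this is deduced from the slicing conjecture, which is proved in \cite{KL}. The combined statement is recorded in \cite[Lemma 72]{RR}. Since $\mu(\Gamma)^2\le\mu(\Gamma')^2+\mu(\Gamma/\Gamma')^2$ for saturated $\Gamma'$, it follows that
\begin{equation}\label{eq:cover}
\mu(\Gamma)\le C_0\sigma_m\sqrt m .
\end{equation}

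\begin{lem}\label{lem:vanish}
Let $\beta:\Gamma\times\Gamma\to\ZZ$ be a bilinear form with $|\beta(x,y)|\le\eta^{-2}|x||y|$ on $\Gamma_\RR$. Then $\beta$ vanishes on $\Gamma^{<\eta}\times\Gamma^{<\eta}$.
\end{lem}

\begin{proof}
We may assume $\eta=1$ and $\Gamma=\Gamma^{<1}$. The left and right kernels $\Gamma',\Gamma''$ of $\beta$ are saturated and have the same corank $r$. The induced pairing of $\Gamma/\Gamma'$ and $\Gamma/\Gamma''$ is integral, nondegenerate and bounded by the product of the norms. Taking its determinant gives
\[
1\le\covol(\Gamma/\Gamma')\covol(\Gamma/\Gamma'')\le\sigma_m^{2r}.
\]
Thus $r=0$.
\end{proof}

\begin{lem}\label{lem:covol}
Let $L$ be a quadratic lattice of rank $m$, possibly degenerate. If $\ell(L)>\sqrt m$, then $\covol(L)\ge1$.
\end{lem}

\begin{proof}
Let $L_0$ be the radical of $b$. Then $L/L_0$ is a nondegenerate quadratic lattice, so it has covolume at least $1$. If $L_0$ has rank $r\ge1$, then Minkowski's theorem gives $\ell(L)\le\sqrt r\covol(L_0)^{1/r}$. Hence $\covol(L_0)\ge1$.
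\end{proof}

\subsection{Gaussian sums}

The inequalities in this subsection are standard consequences of Poisson summation; compare \cite{Ban,RS}. Let $G$ be a positive definite quadratic form on $\Gamma_\RR$, and let $G^{-1}$ be the inverse form. Since the Fourier transform of a Gaussian is positive,
\begin{equation}\label{eq:coset}
\sum_{x\in\Gamma}e^{-\pi G(x-z)}\le\sum_{x\in\Gamma}e^{-\pi G(x)}\qquad(z\in\Gamma_\RR).
\end{equation}
Let $u\in\Gamma$ be random, with law proportional to $e^{-\pi G(u)}$. Completing the square in \eqref{eq:coset} gives $\EE\, e^{2\pi\langle v,u\rangle}\le e^{\pi G^{-1}(v)}$. Comparing terms of second order in $v$, we obtain
\begin{equation}\label{eq:second}
\EE\langle v,u\rangle^2\le\frac{G^{-1}(v)}{2\pi}\qquad(v\in\Gamma_\RR).
\end{equation}
For $v>0$ put $\theta(\Gamma,v):=\sum_{x\in\Gamma}e^{-\pi v|x|^2}$. Poisson summation shows that
\begin{equation}\label{eq:mono}
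\theta(\Gamma,v)\le v^{-m/2}\theta(\Gamma,1)\qquad(0<v\le1).
\end{equation}

\begin{lem}\label{lem:mass}
Let $\Gamma$ be a lattice with slopes $\sigma_1,\dots,\sigma_m$.
\begin{enumerate}[label=(\roman*)]
\item For $v>0$ we have $\theta(\Gamma^\vee,v)\le e^{\pi\mu(\Gamma)^2/v}$.
\item We have $\theta(\Gamma,1)\le e^{\pi C_0^2m}\prod_i\max(1,\sigma_i^{-1})$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P(z):=\sum_{x\in\Gamma}e^{-\pi|x-z|^2/v}$. Averaging the terms $x$ and $-x$ gives $P(z)\ge e^{-\pi|z|^2/v}P(0)$. As $P$ is periodic, $P\ge e^{-\pi\mu(\Gamma)^2/v}P(0)$ everywhere. By Poisson summation, $P(0)$ is $\theta(\Gamma^\vee,v)$ times the mean value of $P$. This proves (i).

By \eqref{eq:coset}, $\theta(\Gamma,1)\le\theta(\Gamma',1)\theta(\Gamma/\Gamma',1)$ for saturated $\Gamma'$. So in (ii) we may assume $\Gamma=\sigma M$ with $M$ stable. By \eqref{eq:mono}, $\theta(\sigma M,1)\le\max(1,\sigma^{-1})^m\theta(M,1)$. Now apply (i) and Theorem \ref{thm:cover} to $M^\vee$.
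\end{proof}

\subsection{Eigenvalues}\label{ssec:eigen}

Let $L$ be a quadratic lattice of rank $m$. Define the self-adjoint operator $B$ by $b(x,y)=\langle Bx,y\rangle$. Then $BL\subset L^\vee$. Let $e_1,\dots,e_m$ be an orthonormal eigenbasis, with eigenvalues $\lambda_i\in[-1,1]$, and let $x_i$ be the corresponding coordinates. For $0<\tau\le1$ put
\[
\|x\|_\tau^2:=\sum_i\max(\tau,|\lambda_i|)\,x_i^2 .
\]
Then $\|x\|_\tau\ge\tau^{1/2}|x|$, and $(L,\|\cdot\|_\tau,b)$ is again a quadratic lattice. If exactly $r$ eigenvalues satisfy $|\lambda_i|>\tau$, then
\begin{equation}\label{eq:tau}
\covol(L,\|\cdot\|_\tau)\le\tau^{(m-r)/2}\covol(L).
\end{equation}

\section{Reduction to a minimal counterexample}\label{sec:red}

In this section we fix integers $d\ge1$ and $n\ge 2d+9$ and a real number $K\ge2$. Put $h:=n-d$, so that $2h-n\ge9$.

\begin{prop}\label{prop:red}
Let $L_*$ be a quadratic lattice of rank $n$ and covolume $\Delta_*\ge1$ with a totally isotropic sublattice of rank $d$. Suppose $\ell(L_*)>2K\sqrt n\,\Delta_*^{1/d}$. Then there are a real number $S\ge1$ and a quadratic lattice $L$, of rank $m$ with $h<m\le n$ and of covolume $\Delta$, such that the following hold.
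\begin{enumerate}[label=(\alph*)]
\item We have $\ell(L)>K\sqrt n\,S$ and $\Delta\le S^{m-h}$.
\item The form $b$ is even, and both $1$ and $-1$ are eigenvalues of $B$.
\item Let $W\subset L$ be a sublattice of corank $j$, let $c\ge1$ be an integer, and let $(KS)^{-1}\le\eta\le1$. Let $\|\cdot\|$ be a Euclidean norm on $W_\RR$ with $\|x\|\ge\eta|x|$, such that $(W,\|\cdot\|,b/c)$ is a quadratic lattice. Then $\covol(W,\|\cdot\|)\ge1$. If $j<m-h$, then also
\[
\covol(W,\|\cdot\|)\ge\tfrac14\Delta\,\eta^{m-h-j}S^{-j}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Put $S_*:=2\Delta_*^{1/d}$. Let $\mathcal C$ be the class of pairs $(L,S)$ where $L$ is a quadratic lattice, possibly degenerate, of some rank $m$ with $h<m\le n$, such that $L$ has a totally isotropic sublattice of rank $m-h$, and
\[
K^{-1}\le S\le S_*,\qquad \ell(L)>K\sqrt n\,S .
\]
For such a pair put $\Psi(L,S):=\covol(L)/S^{m-h}$. By Lemma \ref{lem:covol} we have $\covol(L)\ge1$. Therefore $\Psi_0:=\inf_{\mathcal C}\Psi$ is positive, and
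\begin{equation}\label{eq:S1}
\Psi(L,S)\le1\quad\text{implies}\quad S\ge1 .
\end{equation}
Since $\Psi(L_*,S_*)\le\frac12$, there is a pair with $\Psi\le\min(\frac12,2\Psi_0)$. The vectors with $b(x,x)$ even form a sublattice of index at most $2$. Passing to it, we obtain $(L,S)\in\mathcal C$ with $b$ even and
\begin{equation}\label{eq:min}
\Psi(L,S)\le\min(1,4\Psi_0).
\end{equation}

Let $\tau_0:=\min(\max_i\lambda_i,-\min_i\lambda_i)$. It is nonnegative because $L$ has a nonzero isotropic vector. Let $\tau\in[\tau_0,1]$ satisfy $\tau^{1/2}S\ge K^{-1}$. The eigenvalues with $|\lambda_i|>\tau$ all have the same sign. A definite subspace meets a totally isotropic one trivially, so there are at most $h$ of these eigenvalues. By \eqref{eq:tau}, the pair $((L,\|\cdot\|_\tau),\tau^{1/2}S)$ lies in $\mathcal C$ and satisfies \eqref{eq:min}.

If $\tau_0^{1/2}S<1$, we could choose such a $\tau$ with $\tau^{1/2}S<1$, contrary to \eqref{eq:S1}. Hence we may take $\tau=\tau_0$. For the new norm the eigenvalues are $\lambda_i/\max(\tau_0,|\lambda_i|)$, and they include $\pm1$. We replace $(L,S)$ by this pair. Then (a) and (b) hold.

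In (c), the quadratic lattice $W$ has $\ell(W)>K\sqrt n\,\eta S\ge\sqrt n$. So its covolume is at least $1$ by Lemma \ref{lem:covol}. Suppose $j<m-h$. Then $W$ has a totally isotropic sublattice of rank $m-j-h$, so $(W,\eta S)\in\mathcal C$. The assertion is the inequality $\Psi(W,\eta S)\ge\Psi_0\ge\frac14\Psi(L,S)$.
\end{proof}

\begin{cor}\label{cor:red}
Let $L$ and $S$ be as in Proposition \ref{prop:red}.
\begin{enumerate}[label=(\roman*)]
\item All slopes of $L$ are at most $4S$. In particular, $\mu(L)\le4C_0S\sqrt m$.
\item At least $h-4$ eigenvalues satisfy $|\lambda_i|>\frac12$.
\item For an integer $1\le c\le K^2$, the sublattice $L_c:=\{x\in L:b(x,L)\subset c\ZZ\}$ has index at least $\frac14c^{h/2}$.
\end{enumerate}
\end{cor}

\begin{proof}
Each part is a case of Proposition \ref{prop:red}(c). With $c=\eta=1$ and the original norm, a sublattice of corank $j$ has covolume at least $\frac14\Delta S^{-j}$. For $j\ge m-h$ this holds because $\Delta\le S^j$. The last proper member of the canonical filtration has covolume $\Delta\sigma_m^{-j}$, where $j\ge1$ is its corank. So $\sigma_m\le4S$, and (i) follows from \eqref{eq:cover}.

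For (ii), take $W=L$ with the norm $\|\cdot\|_{1/2}$ and $\eta=2^{-1/2}$. By \eqref{eq:tau}, the number $r$ of eigenvalues in question satisfies $2^{-(m-r)/2}\ge\frac14 2^{-(m-h)/2}$.

For (iii), take $W=L_c$ with the norm $c^{-1/2}|\cdot|$ and $\eta=c^{-1/2}$. This gives $[L:L_c]\,c^{-m/2}\ge\frac14c^{-(m-h)/2}$.
\end{proof}

\section{Exponential sums}\label{sec:exp}

From here to the end of \S\ref{ssec:upper} we use four constants $\delta,T_0,K_0,n_0$, chosen in this order. The constant $\delta\in(0,\frac12)$ is sufficiently small, and each of the others is sufficiently large in terms of the preceding ones. Put
\[
K:=\frac{3K_0}{\delta},\qquad \varepsilon:=\frac{32\pi C_0^2}{\delta^2K_0^2}.
\]
Thus $\varepsilon$ is as small as we wish in terms of $\delta$ and $T_0$. We assume that $n\ge n_0$ and that $L$ and $S$ are as in Proposition \ref{prop:red}. Note that $m>h>n/2$, so $m$ is large and $h>m/2$. Let $Q(x):=\frac12b(x,x)$. It is integral on $L$.

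\subsection{The weights}

By Proposition \ref{prop:red}(b), we can number the eigenvalues so that $\lambda_1=\pm1$ and $\lambda_1\tr B\le0$. For complex $t$ with $|\mathrm{Re}\,t|\le\frac12$, put
\[
\kappa_1(t):=\delta^{-2}-t\lambda_1,\qquad \kappa_i(t):=1-t\lambda_i\quad(i\ge2).
\]
For real $t$, all $\kappa_i(t)$ lie in $[\frac12,2\delta^{-2}]$. By Corollary \ref{cor:red}(ii), at least $m/3$ indices $i$ satisfy
\begin{equation}\label{eq:many}
|\lambda_i|/\kappa_i(t)\ge\tfrac13 .
\end{equation}
Let $K_0S\le s\le KS$. Define
\[
G_t(x):=\sum_i\kappa_i(t)x_i^2=G_0(x)-2tQ(x),\qquad g_w(t):=\pi s^2\sum_i\frac{w_i^2}{\kappa_i(t)}.
\]
For $\zeta\in L_\RR$, Poisson summation gives
\begin{equation}\label{eq:poisson}
\sum_{x\in L}e^{-\pi G_t(x)/s^2}e(\langle\zeta,x\rangle)=\frac{s^m}{\Delta}\prod_i\kappa_i(t)^{-1/2}\sum_{w\in L^\vee}e^{-g_{w-\zeta}(t)}.
\end{equation}
Let $\Theta_s(t)$ be the value of \eqref{eq:poisson} at $\zeta=0$. From now on $t\in[-\frac12,\frac12]$ is real. Keeping only the term $w=0$, we have
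\begin{equation}\label{eq:lower}
\Theta_s(t)\ge\frac{s^m}{\Delta}\prod_i\kappa_i(t)^{-1/2}.
\end{equation}

Let $\PP_{s,t}$ be the law on $L$ proportional to $e^{-\pi G_t(u)/s^2}$, and let $\EE=\EE_{s,t}$ be its expectation. Let $\EE^\vee$ be the expectation for the law on $L^\vee$ proportional to $e^{-g_w(t)}$. By Lemma \ref{lem:mass}(i) and Corollary \ref{cor:red}(i),
\begin{equation}\label{eq:dual}
\sum_{w\in L^\vee}e^{-g_w(t)/v}\le\theta\Big(L^\vee,\frac{\delta^2s^2}{2v}\Big)\le e^{\varepsilon vm}\qquad(v>0).
\end{equation}
In particular $\EE^\vee e^{g_w(t)/2}\le e^{2\varepsilon m}$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\EE^\vee g_w(t)\le4\varepsilon m,\qquad \EE^\vee e^{\vartheta g_w(t)}\le e^{4\vartheta\varepsilon m}\quad(0\le\vartheta\le\tfrac12).
\end{equation}

Our aim in this section is to bound, uniformly in $s$ and $t$, the function
\[
\Phi(\alpha):=\sup_{\zeta\in L_\RR}\big|\EE\, e(\alpha Q(u)+\langle\zeta,u\rangle)\big|\qquad(\alpha\in\RR/\ZZ).
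\]
We sort the points $\alpha$ according to
\[
T(\alpha):=\min_{0\ne(a,c)\in\ZZ^2}\big(c^2+s^4(c\alpha-a)^2\big).
\]
This is the minimum of a binary form of determinant $s^4$, so $T(\alpha)\le2s^2<s^4$. It is therefore attained at a pair with $c\ge1$ and $\gcd(a,c)=1$. Writing $\alpha=a/c+\xi/s^2$, we have $T(\alpha)=c^2(1+\xi^2)\ge1$. For $T\ge1$ it follows that
\begin{equation}\label{eq:measure}
\operatorname{meas}\{\alpha\in\RR/\ZZ:T(\alpha)\le T\}\le\sum_{c\le\sqrt T}c\cdot\frac{2\sqrt T}{cs^2}\le\frac{2T}{s^2}.
\end{equation}

\subsection{Major arcs}

\begin{lem}\label{lem:major}
Let $\alpha=a/c+\xi/s^2$ with $\gcd(a,c)=1$ and $\xi\in\RR$.
\begin{enumerate}[label=(\roman*)]
\item If $c=1$, then $\Phi(\alpha)\le(1+\xi^2/9)^{-m/12}e^{16\varepsilon m\xi^2}$.
\item If $2\le c\le K^2$, then $\Phi(\alpha)\le2c^{-m/8}e^{\varepsilon mc^2(1+4\xi^2)}$.
\end{enumerate}
\end{lem}

\begin{proof}
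Multiplying the weight by $e(\xi Q(x)/s^2)$ replaces $t$ by $t+i\xi$. Since $|\lambda_i|/\kappa_i(t)\le2$, we have
\[
\mathrm{Re}\,g_w(t+i\xi)\ge\frac{g_w(t)}{1+4\xi^2}.
\]
Suppose $c=1$. By \eqref{eq:poisson}, \eqref{eq:coset} and \eqref{eq:many},
\[
\Phi(\alpha)\le(1+\xi^2/9)^{-m/12}\,\frac{\sum_we^{-g_w(t)/(1+4\xi^2)}}{\sum_we^{-g_w(t)}}.
\]
The quotient is $\EE^\vee e^{\vartheta g_w(t)}$ with $\vartheta=4\xi^2/(1+4\xi^2)$. It is at most $e^{16\varepsilon m\xi^2}$, by \eqref{eq:jensen} if $4\xi^2\le1$ and by \eqref{eq:dual} otherwise. This proves (i).

For (ii), the function $e(aQ(x)/c)$ is periodic modulo $cL$. Expand it as
\[
e(aQ(x)/c)=\sum_{\nu\in c^{-1}L^\vee/L^\vee}\mathfrak g(\nu)e(\langle\nu,x\rangle).
\]
Squaring the Gauss sum gives
\[
|\mathfrak g(\nu)|^2\le c^{-2m}\sum_{x\in L/cL}\Big|\sum_{y\in L/cL}e(ab(x,y)/c)\Big|=[L:L_c]^{-1}.
\]
So $|\mathfrak g(\nu)|\le2c^{-m/8}$ by Corollary \ref{cor:red}(iii). Apply \eqref{eq:poisson} for each $\nu$. Then use \eqref{eq:lower}, and \eqref{eq:coset} for the lattice $c^{-1}L^\vee$. We obtain
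\[
\Phi(\alpha)\le2c^{-m/8}\sum_{w\in c^{-1}L^\vee}e^{-g_w(t)/(1+4\xi^2)}.
\]
Now (ii) follows from \eqref{eq:dual} with $v=c^2(1+4\xi^2)$.
\end{proof}

\subsection{Minor arcs}

\begin{lem}\label{lem:minor}
There is a constant $C_\delta\ge1$, depending only on $\delta$, such that for all $\alpha$
\[
\Phi(\alpha)^2\le C_\delta^m\max_{0\le j\le m-h}T(\alpha)^{-(h-j)/4}K_0^{-j}.
\]
\end{lem}

\begin{proof}
The value of $C_\delta$ may change from line to line. We square the sum defining $\Phi$ and write the two variables as $y+x$ and $y$. We have
\[
G_t(y+x)+G_t(y)=2G_t(y+x/2)+\tfrac12G_t(x),
\]
and the part of the phase that depends on $y$ is $e(\langle\alpha Bx,y\rangle)$. Apply Poisson summation in $y$ and take absolute values. Together with \eqref{eq:lower} this gives
\[
\Phi(\alpha)^2\le\frac{\Delta}{s^m}\prod_i\kappa_i(t)^{1/2}\sum_{x\in L}\sum_{w\in L^\vee}\exp\Big(-\frac{\pi G_t(x)}{2s^2}-\frac{g_{w-\alpha Bx}(t)}2\Big).
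\]
Consider the lattice of rank $2m$
\[
\Lambda:=\big\{p=(p_1,p_2)=\big(x/s,\ s(w-\alpha Bx)\big):x\in L,\ w\in L^\vee\big\}\subset L_\RR\oplus L_\RR .
\]
The double sum is at most $\theta(\Lambda,\delta^2/4)$. Hence by \eqref{eq:mono}
\begin{equation}\label{eq:weyl}
\Phi(\alpha)^2\le C_\delta^m\,\Delta s^{-m}\,\theta(\Lambda,1).
\end{equation}

Let $p,p'\in\Lambda$ correspond to $(x,w)$ and $(x',w')$. The standard symplectic form
\[
\langle p_1,p_2'\rangle-\langle p_2,p_1'\rangle=\langle x,w'\rangle-\langle w,x'\rangle
\]
is integral on $\Lambda$. By Lemma \ref{lem:vanish} it vanishes on $\Lambda^{<1}$. So at most $m$ slopes of $\Lambda$ are less than $1$. Let $(a,c)$ attain $T:=T(\alpha)$, with $c\ge1$. Put
\[
\eta:=T^{-1/4},\qquad \Lambda_0:=\Lambda^{<\eta},\qquad k:=\operatorname{rank}\Lambda_0 .
\]
Since $1\le T\le2s^2\le(KS)^4$, we have $(KS)^{-1}\le\eta\le1$. At most $m-k$ slopes of $\Lambda$ lie in $[\eta,1)$. Thus Lemma \ref{lem:mass}(ii) gives
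\begin{equation}\label{eq:shrink}
\theta(\Lambda,1)\le e^{2\pi C_0^2m}\,\frac{\eta^{k-m}}{\covol(\Lambda_0)}.
\end{equation}

Next consider the integral bilinear form on $\Lambda$
\[
\beta(p,p'):=c\langle x,w'\rangle-a\,b(x,x')=c\langle p_1,p_2'\rangle+s^2(c\alpha-a)\langle p_1,Bp_1'\rangle .
\]
By the Cauchy--Schwarz inequality $|\beta(p,p')|\le T^{1/2}|p||p'|=\eta^{-2}|p||p'|$. So $\beta$ vanishes on $\Lambda_0$, by Lemma \ref{lem:vanish}. As $\gcd(a,c)=1$, it follows that $c$ divides $b(x,x')$ for $p,p'\in\Lambda_0$. Moreover, on the real span of $\Lambda_0$ we have
\[
c\cdot\frac{b(x,x')}c=s^2\langle p_1,Bp_1'\rangle,\qquad s^2(c\alpha-a)\cdot\frac{b(x,x')}c=-s^2\langle p_1,p_2'\rangle .
\]
Squaring and adding these identities gives
\begin{equation}\label{eq:dom}
|b(x,x')|/c\le s^2\eta^2|p||p'| .
\end{equation}

Let $W\subset L$ be the image of $\Lambda_0$ under $p\mapsto x$. Let $j$ be its corank, so that $m-j\le k$. Equip $W$ with $s\eta$ times the quotient norm from $\Lambda_0$, and denote this norm by $\|\cdot\|$. Then $\|x\|\ge\eta|x|$, and $(W,\|\cdot\|,b/c)$ is a quadratic lattice by \eqref{eq:dom}. The kernel of $\Lambda_0\to W$ is a sublattice of $sL^\vee$. It has covolume at least $1$, since the slopes of $L$ are at most $4S\le s$. Therefore
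\[
\covol(W,\|\cdot\|)\le(s\eta)^{m-j}\covol(\Lambda_0).
\]
Combining this with \eqref{eq:weyl}, \eqref{eq:shrink} and $\eta^{k-m}\le\eta^{-j}$, we find
\[
\Phi(\alpha)^2\le C_\delta^m\,\frac{\Delta\,\eta^m(s\eta^2)^{-j}}{\covol(W,\|\cdot\|)}.
\]

We finish with Proposition \ref{prop:red}(c). If $j<m-h$, it gives
\[
\Phi(\alpha)^2\le C_\delta^m\,\eta^{h-j}(S/s)^j .
\]
Suppose $j\ge j_0:=m-h$. We use $\covol(W,\|\cdot\|)\ge1$ and $\Delta\le S^{j_0}$. Since $s\eta^2\ge2^{-1/2}$, we also have $(s\eta^2)^{-j}\le2^{m/2}(s\eta^2)^{-j_0}$. This gives the same bound with $j_0$ in place of $j$. As $S/s\le K_0^{-1}$, the lemma follows.
\end{proof}

\begin{prop}\label{prop:Phi}
We have $\Phi(\xi/s^2)\le e^{-m\xi^2/200}$ for $|\xi|\le1$, and
\[
\int_{s^{-2}\le|\alpha|\le1/2}\Phi(\alpha)\,d\alpha\le\frac1{ms^2}.
\]
In particular, $\PP_{s,t}\big(Q(z+u)=0\big)\ll s^{-2}m^{-1/2}$ for every $z\in L$.
\end{prop}

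\begin{proof}
For $|\xi|\le1$ we have $\log(1+\xi^2/9)\ge\xi^2/10$. So the first assertion follows from Lemma \ref{lem:major}(i), as $\varepsilon$ is small.

Let $s^{-2}\le|\alpha|\le\frac12$, and suppose first that $T(\alpha)=c^2(1+\xi^2)\le T_0$. If $c=1$, then $|\xi|\ge1$ and $\Phi(\alpha)\le e^{-m/120+16\varepsilon mT_0}$. If $c\ge2$, then $\Phi(\alpha)\le2^{1-m/8}e^{4\varepsilon mT_0}$. In both cases $\Phi(\alpha)\le e^{-m/200}$. By \eqref{eq:measure} these points contribute at most $2T_0e^{-m/200}s^{-2}$ to the integral.

Now suppose $T(\alpha)>T_0$. We may assume $T_0^{1/8}\ge e^2C_\delta$ and $K_0\ge T_0^{1/4}$. For $j\le m-h$ we have $h-j\ge2h-n\ge9$. Hence Lemma \ref{lem:minor} gives
\[
\Phi(\alpha)^2\le C_\delta^m\,T_0^{-h/4}\Big(\frac{T_0}{T(\alpha)}\Big)^{9/4}\le e^{-2m}\Big(\frac{T_0}{T(\alpha)}\Big)^{9/4}.
\]
Split the range of $T(\alpha)$ dyadically and use \eqref{eq:measure}. These points contribute at most
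\[
e^{-m}\sum_{k\ge0}2^{-9k/8}\,\frac{2^{k+2}T_0}{s^2}\ll\frac{T_0e^{-m}}{s^2}.
\]
The second assertion follows because $m$ is large in terms of $T_0$.

Finally, $Q(z+u)=Q(z)+\langle Bz,u\rangle+Q(u)$ is an integer. Thus
\begin{equation}\label{eq:circle}
\PP_{s,t}\big(Q(z+u)=0\big)=\int_{-1/2}^{1/2}\EE\, e(\alpha Q(z+u))\,d\alpha,\qquad |\EE\, e(\alpha Q(z+u))|\le\Phi(\alpha),
\end{equation}
which gives the last assertion.
\end{proof}

\section{A limit theorem}\label{sec:limit}

Let $u$ have law $\PP_{s,t}$, and put $Y:=2\pi Q(u)/s^2$ and $F(t):=\log\Theta_s(t)$. Then
\[
\EE\,Y=F'(t),\qquad \Var Y=F''(t),\qquad \EE\, e^{i\xi Y}=\frac{\Theta_s(t+i\xi)}{\Theta_s(t)}.
\]
By \eqref{eq:poisson} we have $F=F_0+F_1$, where
\[
F_0(t):=\log\frac{s^m}\Delta-\frac12\sum_i\log\kappa_i(t),\qquad F_1(t):=\log\sum_{w\in L^\vee}e^{-g_w(t)}.
\]
The derivatives of $F_0$ do not depend on $s$. By \eqref{eq:many},
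\begin{equation}\label{eq:F0}
\frac m{54}\le F_0''(t)=\frac12\sum_i\frac{\lambda_i^2}{\kappa_i(t)^2}\le2m .
\end{equation}
Put
\[
M:=F_0'(0)=\tfrac12\tr B+O(1),\qquad I:=\Big[M-\frac m{200},\,M+\frac m{200}\Big].
\]
Let $V(t)$ be the variance of $g_w'(t)$ under $\EE^\vee$. We call $t$ \textbf{regular} for $s$ if $V(t)\le\sqrt\varepsilon\,m$. Let $R_s$ be the set of values $F'(t)$ at regular $t$. Fix an absolute constant $\Omega$ such that
\begin{equation}\label{eq:Omega}
\int_{|y|>\Omega}e^{-y^2/200}\,dy\le\tfrac14 .
\end{equation}

\begin{prop}\label{prop:limit}
\begin{enumerate}[label=(\roman*)]
\item The set $I\setminus R_s$ has measure at most $144\sqrt\varepsilon\,m$.
\item Let $t$ be regular, and put $\nu:=F_0''(t)/m\in[\frac1{54},2]$. Then $\Var Y\le3m$, and for $|y|\le\Omega$
\[
\EE\exp\Big(iy\,\frac{Y-F'(t)}{\sqrt m}\Big)=e^{-\nu y^2/2}+O\big(\sqrt\varepsilon+m^{-1/2}\big).
\]
\end{enumerate}
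\end{prop}

\begin{proof}
Since $|\kappa_i(t+i\xi)|\ge\kappa_i(t)\ge\frac12$ for real $\xi$, we have
\begin{equation}\label{eq:gder}
|g_w'(t)|\le2g_w(t),\qquad g_w''(t)\ge0,\qquad |g_w''(t+i\xi)|\le8g_w(t).
\end{equation}
Differentiating $F_1$ gives
\[
F_1'(t)=-\EE^\vee g_w'(t),\qquad F_1''(t)=V(t)-\EE^\vee g_w''(t).
\]
By \eqref{eq:jensen} we have $|F_1'|\le8\varepsilon m$ and $0\le\EE^\vee g_w''\le32\varepsilon m$. Integrating the formula for $F_1''$, we get
\[
\int_{-1/2}^{1/2}V(t)\,dt\le48\varepsilon m .
\]
So the set of $t$ that are not regular has measure at most $48\sqrt\varepsilon$. As $0\le F''\le2m+V$, its image under $F'$ has measure at most $96\sqrt\varepsilon\,m+48\varepsilon m$. On the other hand, \eqref{eq:F0} and the bound for $F_1'$ show that $F'([-\frac12,\frac12])$ contains $I$. This proves (i), and also the bound for $\Var Y$ in (ii).

Put $\xi:=y/\sqrt m$. By \eqref{eq:poisson},
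\[
\EE\, e^{i\xi Y}=e^{F_0(t+i\xi)-F_0(t)}\;\EE^\vee e^{g_w(t)-g_w(t+i\xi)}.
\]
The third derivative of $F_0$ is $O(m)$ on the line $t+i\RR$. So the first factor equals
\[
e^{i\xi F_0'(t)-\nu y^2/2}\big(1+O(m^{-1/2})\big).
\]
By \eqref{eq:gder}, $g_w(t+i\xi)-g_w(t)$ differs from $i\xi g_w'(t)$ by at most $4\xi^2g_w(t)$. By \eqref{eq:jensen}, the second factor therefore differs from $\EE^\vee e^{-i\xi g_w'(t)}$ by at most
\[
\EE^\vee\big(e^{4\xi^2g_w(t)}-1\big)\le e^{16\varepsilon y^2}-1\ll\varepsilon .
\]
Finally, $g'_w(t)$ has mean $-F_1'(t)$ and variance $V(t)\le\sqrt\varepsilon\,m$. Hence
\[
\EE^\vee e^{-i\xi g_w'(t)}=e^{i\xi F_1'(t)}+O(\xi^2V(t))=e^{i\xi F_1'(t)}+O(\sqrt\varepsilon).
\]
Multiplying the two factors gives (ii).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{The upper bound}\label{ssec:upper}

\begin{prop}\label{prop:core}
Let $d\ge1$ and $n\ge\max(n_0,2d+9)$. Let $L_*$ be a quadratic lattice of rank $n$ and covolume $\Delta_*\ge1$ with a totally isotropic sublattice of rank $d$. Then $\ell(L_*)\le2K\sqrt n\,\Delta_*^{1/d}$.
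\end{prop}

\begin{proof}
Suppose not, and let $L$ and $S$ be given by Proposition \ref{prop:red}. Put
\[
s':=K_0S,\qquad s:=s'/\delta .
\]
Then $s'$, $s$ and $2s$ all lie in $[K_0S,KS]$. We will find a nonzero isotropic vector of $L$ of length at most $2s\sqrt m$. Since $2s\sqrt m\le K\sqrt n\,S$, this contradicts Proposition \ref{prop:red}(a). The vector has the form $z_0+u'+u$. The first term cancels the mean value of $Q(u)$ approximately, and the second moves the target into $R_s$.

Let $\rho\ge0$ satisfy $2\pi\rho^2/s^2=|\tr B|$. Then $\rho\le s\sqrt{m/2\pi}$. By the choice of $\lambda_1$ we have $2\pi Q(\rho e_1)/s^2=-\frac12\tr B$. By Corollary \ref{cor:red}(i) there is $z_0\in L$ with
\[
|z_0-\rho e_1|\le4C_0S\sqrt m\le\delta s\sqrt m .
\]
Therefore $2\pi Q(z_0)/s^2=-M+O(\delta m)$. As $\delta$ is small, the map
\[
r'\longmapsto r:=-\frac{2\pi Q(z_0)}{s^2}-\delta^2r'
\]
sends $I$ into $I$. By Proposition \ref{prop:limit}(i), the image of $I\cap R_{s'}$ has measure at least $\delta^2m/200$. This exceeds $144\sqrt\varepsilon\,m$, so the image meets $R_s$. Fix $r'\in R_{s'}$ whose image $r$ lies in $R_s$. Let $t'$ and $t$ be corresponding regular parameters for $s'$ and $s$.

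Let $u'$ have law $\PP_{s',t'}$, and put $Y':=2\pi Q(u')/s'^2$. By \eqref{eq:second} and Proposition \ref{prop:limit}(ii),
\[
\EE|u'|^2\ll\delta^2s^2m,\qquad \EE\, b(z_0,u')^2\ll\delta^2s^4m,\qquad \EE(Y'-r')^2\le3m .
\]
By Markov's inequality, we can fix a value of $u'$ for which each of these three quantities is at most four times its mean. Put $z:=z_0+u'$. Then
\begin{equation}\label{eq:z}
|z-\rho e_1|\ll\delta s\sqrt m,\qquad \frac{2\pi Q(z)}{s^2}+r=\frac{2\pi b(z_0,u')}{s^2}+\delta^2(Y'-r')=O(\delta\sqrt m).
\end{equation}
In particular, $|z|\le s\sqrt m$.

Now let $u$ have law $\PP_{s,t}$, and put $X:=2\pi Q(z+u)/s^2$. We have
\[
b(z,u)=\rho\lambda_1u_1+\langle B(z-\rho e_1),u\rangle .
\]
Since $\kappa_1(t)\ge\frac12\delta^{-2}$, \eqref{eq:second} gives $\EE\, u_1^2\ll\delta^2s^2$. With \eqref{eq:second} and \eqref{eq:z} for the other term, we get $\EE\, b(z,u)^2\ll\delta^2s^4m$. Hence, by \eqref{eq:z} again,
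\[
\EE\,|X-(Y-r)|\ll\delta\sqrt m .
\]
As $r=F'(t)$, Proposition \ref{prop:limit}(ii) shows that for $|y|\le\Omega$
\begin{equation}\label{eq:char}
\EE\, e^{iyX/\sqrt m}=e^{-\nu y^2/2}+O\big(\delta+\sqrt\varepsilon+m^{-1/2}\big).
\end{equation}
Substitute $\alpha=y/(s^2\sqrt m)$ in \eqref{eq:circle}. By Proposition \ref{prop:Phi},
\[
s^2\sqrt m\;\PP_{s,t}(X=0)=\int_{|y|\le\sqrt m}\EE\, e^{iyX/\sqrt m}\,dy+O(m^{-1/2}),
\]
and the integrand is at most $e^{-y^2/200}$ in absolute value. The same bound holds for $e^{-\nu y^2/2}$. So \eqref{eq:char} and \eqref{eq:Omega} give
\begin{equation}\label{eq:hit}
s^2\sqrt m\;\PP_{s,t}(X=0)\ge\sqrt{2\pi/\nu}-\tfrac12-O\big(\delta+\sqrt\varepsilon+m^{-1/2}\big)\ge1 .
\end{equation}

It remains to discard long vectors and the zero vector. If $|u|>s\sqrt m$, then $G_t(u)>s^2m/2$, and so
\[
e^{-\pi G_t(u)/s^2}\le e^{-m}e^{-\pi G_t(u)/(2s)^2}.
\]
By \eqref{eq:poisson} we have $\Theta_{2s}(t)\le2^m\Theta_s(t)$. Applying Proposition \ref{prop:Phi} with $2s$ in place of $s$, we obtain
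\[
\PP_{s,t}\big(X=0,\ |u|>s\sqrt m\big)\le(2/e)^m\,\PP_{2s,t}\big(Q(z+u)=0\big)\ll\frac{(2/e)^m}{s^2\sqrt m}.
\]
Also $\Delta\le S^{m-2}$ and $s\ge2S$. Thus by \eqref{eq:lower}
\[
\PP_{s,t}(u=-z)\le\frac1{\Theta_s(t)}\ll\delta^{-1}(3/2)^{m/2}\,2^{-m}s^{-2}.
\]
For large $m$, the sum of these two probabilities is less than $s^{-2}m^{-1/2}$. By \eqref{eq:hit}, there is $u\ne-z$ with $|u|\le s\sqrt m$ and $Q(z+u)=0$. Then $z+u$ is the required vector.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
The constants $K$ and $n_0$ are absolute, and we may assume $n_0\ge100$. For $n<n_0$ apply Theorem \ref{thm:old}. For $n\ge n_0$ and $n\ge2d+9$ apply Proposition \ref{prop:core}; this includes the case $d=1$. Suppose finally that $n\ge n_0$ and $n\le2d+8$. Since $n\ge2d$, Proposition \ref{prop:core} applies with $d-5$ in place of $d$. It gives $\ell(L)\le2K\sqrt n\,\Delta^{1/(d-5)}$. If $\Delta\le e^{n^2}$, then
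\[
\Delta^{1/(d-5)}\le\Delta^{1/d}\exp\Big(\frac{5n^2}{d(d-5)}\Big)\ll\Delta^{1/d}.
\]
In every case we also have $\ell(L)\ll\sqrt n\,\Delta$, because $\Delta\ge1$.
\end{proof}

\subsection{The lower bound}

We use the theorem of Conway and Thompson \cite[Chapter II, Theorem 9.5]{MH}. It implies that there is an absolute constant $c_0>0$ such that, for every $k\ge1$, there is a positive definite unimodular lattice $E_k$ of rank $k$ whose nonzero vectors satisfy $|x|^2\ge c_0k$.

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $L:=E_{n-d}\oplus\ZZ^d$. Equip it with the form $|x|^2-|y|^2$ and the squared norm $|x|^2+\Delta^{2/d}|y|^2$. It is a quadratic lattice of covolume $\Delta$. The form is odd, indefinite and unimodular, hence diagonalizable over $\ZZ$ \cite[Chapter II, Theorem 4.3]{MH}. So its Witt index is $d$. A nonzero isotropic vector has $|y|^2=|x|^2\ge c_0(n-d)\ge c_0n/2$. Therefore $\ell(L)^2\ge\frac12c_0n\Delta^{2/d}$.
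\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary \ref{cor:matrix}]
Equip $\ZZ^n$ with the form $x^tAy$ and the squared norm $x^t|A|x$, where $|A|:=(A^2)^{1/2}$. This is a quadratic lattice with $\Delta^2=\alpha_1\cdots\alpha_n$. By Theorem \ref{thm:main}(i) it has a nonzero isotropic vector with
\[
\alpha_n|x|^2\le x^t|A|x\le C^2n\,\alpha_1\cdots\alpha_n .
\]
This is the first inequality. For the second, use $\alpha_i\le\|A\|$, or use $\sum_i\alpha_i\le H$ and the inequality of arithmetic and geometric means.

For the last assertion we combine Kneser's example with the lattice $E_k$, where $k:=n-1$. Write a Gram matrix of $E_k$ as $U^tU$, with $U$ lower triangular and $\det U=1$. Fix $n$ and $U$, and let $R\to\infty$. In this proof, the terms $O(\cdot)$ and $o(1)$ may depend on $n$ and $U$. Choose a lower triangular integer matrix $P=RU^{-1}+O(1)$. For $v\in\RR^n$ put
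\[
p(v):=P(v_1,\dots,v_k)^t-(v_2,\dots,v_n)^t,\qquad v^tAv:=|Up(v)|^2-v_1^2 .
\]
The map $v\mapsto(v_1,p(v))$ is triangular with diagonal entries $\pm1$. So $A$ is a Gram matrix of $E_k\oplus\langle-1\rangle$. It is unimodular and has a nonzero integer zero. Moreover $Up(v)=R(v_1,\dots,v_k)^t+O(|v|)$, so $\|A\|=(1+o(1))R^2$.

Let $f\in\RR^n$ be the vector with $p(f)=0$ and $f_n=1$. By Cramer's rule, $|f_1|=|\det P|^{-1}=(1+o(1))R^{-k}$. Let $v$ be a nonzero integer zero of $A$. Then $v_1^2=|Up(v)|^2\ge c_0k$. The vector $v':=v-v_nf$ has last coordinate $0$ and satisfies $p(v')=p(v)$. Hence $|v_1|=|Up(v')|=(1+o(1))R|v'|$. From $|v_1|\le|v'|+|v_n||f_1|$ we conclude that
\[
|v|\ge|v_n|\ge(1-o(1))R^k|v_1|\ge(1-o(1))\sqrt{c_0(n-1)}\;\|A\|^{(n-1)/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:narain}]
A unimodular lattice in $\RR^p\oplus\RR^q$ is a quadratic lattice of covolume $1$. It has a nonzero isotropic vector \cite[Chapter II, \S 4]{MH}. So both upper bounds follow from Theorem \ref{thm:main}(i). For the first lower bound, assume $p\ge q$ and take $E_p\oplus\ZZ^q$. For the second, by \cite[\S 4]{ACHT} there are Narain lattices of charge $c$ in which every nonzero vector satisfies $\frac12|x|^2\ge(1-o(1))\,c/(2\pi e)$ as $c\to\infty$.
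\end{proof}

\end{document}
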